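\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cs}{\mathsf{s}}
\newcommand{\ct}{\mathsf{t}}
\newcommand{\cu}{\mathsf{u}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A dichotomy and a phase transition for Palm measures of the planar Coulomb gas}
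\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take a translation invariant Gibbs state of the two-dimensional one-component plasma at inverse temperature $\beta>0$, and delete the $\ell$ particles nearest to an unknown site. We prove that the remaining configuration always determines $\ell$, and that it determines the site, up to an error of order one, if and only if $\beta\ell^2>4$. The first statement is part of an equivalence--singularity dichotomy for reduced Palm measures, which answers in the plane a question of Osada and Shirai. The second is a phase transition with an exact critical point. In particular, a particle has a conditional distribution on the whole plane, given all the others, if and only if $\beta>4$. No assumption is made on the energy of the state or on the decay of its correlations.

\bigskip
\noindent\textsf{Coulomb gas; Palm measure; absolute continuity; singularity; phase transition}
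\end{abstract}

\section{Introduction}\label{s:1}

The planar Coulomb gas, or two-dimensional one-component plasma, is the system of $N$ points in $\C$ whose joint density is proportional to
\begin{equation}\label{:gas}
\prod_{1\le i<j\le N}|z_i-z_j|^{\beta}\prod_{i=1}^N e^{-\beta|z_i|^2/2},\qquad \beta>0 .
\end{equation}
For $\beta=2$ it is determinantal and converges, as $N\to\infty$, to the Ginibre point process. For general $\beta$ the infinite system is described by its local conditional distributions. We call a translation invariant point process of finite intensity a \emph{$\beta$-Coulomb process} if it solves the canonical Dobrushin--Lanford--Ruelle (DLR) equations associated with \eqref{:gas}; see Definition~\ref{d:coulomb}.

Osada and Shirai \cite{OS} discovered that the Ginibre process keeps a record of deleted particles. Its reduced Palm measures of equal order are equivalent, and those of different orders are singular. Their proof uses the determinantal structure. At the end of their paper they introduced \emph{strict Coulomb point processes}, which in the plane are the translation invariant processes with logarithmic derivative
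\begin{equation}\label{:ld}
\mathsf{d}(x,\ct)=\beta\lim_{r\to\infty}\sum_{|x-t_i|<r}\frac{x-t_i}{|x-t_i|^2},\qquad \ct=\sum_i\delta_{t_i}.
\end{equation}
They asked for a construction of such processes, for a proof of the dichotomy above some threshold $\beta_0$, and whether there is a phase transition in the sense that $\beta_0>0$ \cite[Section 10, Question (iii)]{OS}.

Since then the dichotomy has been extended to large classes of determinantal processes \cite{Bu1,BQ}, and Ghosh \cite{G} has related it to the rigidity and tolerance of \cite{GP}. For general $\beta$, Armstrong and Serfaty \cite{AS} proved that \eqref{:gas} has local limit points. Lebl\'e \cite{L} proved that the bulk limit points of the gas confined to a disk are translation invariant and number rigid, and that they solve DLR equations; the one-dimensional counterpart is \cite{DHLM}. Logarithmic derivatives of Coulomb point processes are computed in \cite{OO}, and Boursier and Lebl\'e \cite{BL} recently proved uniqueness within a class of DLR states for $\beta\le2$. We show in Section~\ref{s:8} that Lebl\'e's limit points are $\beta$-Coulomb processes, and that the $\beta$-Coulomb processes are exactly the planar strict Coulomb point processes of almost sure density $1/\pi$. In particular the latter exist for every $\beta$.

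This paper has two aims. The first is to show that $\beta_0=0$ for every one of these processes. The second, and main, aim is to show that the Palm measures nevertheless undergo a phase transition. It concerns the position of the missing particles rather than their number.

From now on $\beta>0$ is arbitrary and $\mu$ is any $\beta$-Coulomb process. We write $\mu_{\x}$ for its reduced Palm measure at $\x\in\C^\ell$, with $\mu_\x=\mu$ if $\ell=0$. We use the version that is continuous in $\x$ in total variation, which exists by Lemma~\ref{l:palm}.

\begin{thm}\label{t:1}
Let $\x\in\C^\ell$ and $\y\in\C^n$. Then $\mu_\x$ and $\mu_\y$ are equivalent when $\ell=n$, and singular when $\ell\ne n$.
\end{thm}

Let $\rho_\ell$ be the $\ell$-point correlation function with respect to Lebesgue measure, and let $\Delta(\x)=\prod_{i<j}(x_i-x_j)$. Fix a smooth radial function $\chi$, nonincreasing in $|z|$, with $\chi=1$ for $|z|\le1/2$ and $\chi=0$ for $|z|\ge1$. Put $\chi_R=\chi(\cdot/R)$.

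\begin{thm}\label{t:2}
The function $Z=\rho_\ell/|\Delta|^\beta$ has a positive continuous extension to $\C^\ell$. For $\x,\y\in\C^\ell$ and $\mu_\y$-a.e.\ $\ct$,
\[
\frac{d\mu_\x}{d\mu_\y}(\ct)=\frac{Z(\y)}{Z(\x)}\prod_{j=1}^\ell\Big\{e^{-\beta(|x_j|^2-|y_j|^2)/2}\lim_{R\to\infty}\prod_i\Big|\frac{x_j-t_i}{y_j-t_i}\Big|^{\beta\chi_R(t_i)}\Big\}.
\]
\end{thm}

For the limit points of \cite{L}, these two theorems are close to what one obtains by combining \cite{L} with \cite{G}. Here we do not assume that $\mu$ is a limit of finite systems, so the local laws of \cite{AS} are not available.

Theorem~\ref{t:1} says that the missing particles can be counted. We now ask whether they can be found. Let $\ell\ge1$, let $\cs$ have law $\mu$, and let $\zeta$ be an independent uniform point of the disk $D_R=\{|z|<R\}$. An observer sees the infinite configuration $\ct$ obtained by deleting from $\cs$ the $\ell$ points nearest to $\zeta$, and makes a measurable guess $c(\ct)$ of $\zeta$.

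\begin{thm}\label{t:3}
\textup{(1)} If $\beta\ell^2>4$, there is a translation equivariant estimator $c$, not depending on $R$, such that
\[
\lim_{M\to\infty}\ \inf_{R>0}\ \Prob(|c(\ct)-\zeta|<M)=1 .
\]
\textup{(2)} If $\beta\ell^2\le4$, then for every $M$,
\[
\lim_{R\to\infty}\ \sup_{c}\ \Prob(|c(\ct)-\zeta|<M)=0 ,
\]
where the supremum runs over all estimators.
\end{thm}

The estimator in (1) is the point where the electrostatic potential $U_\ct$ of Definition~\ref{d:pot} is largest. To our knowledge the theorem is new even for the Ginibre process, where one missing particle cannot be located but two can.

Theorem~\ref{t:3} follows from the behavior of an integrated likelihood ratio. Put
\[
\nu_z=\mu_{(z,\dots,z)}\quad(\ell\text{ copies of }z),\qquad I_R=\int_{D_R}\frac{d\nu_z}{d\nu_0}\,dz\quad(0<R\le\infty).
\]
Under $\nu_0$ the mean of $I_R$ is $\pi R^2$ for every $\beta$. Its almost sure size is smaller.

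\begin{thm}\label{t:4}
We have
\[
\lim_{R\to\infty}\frac{\log I_R}{\log R}=\Big(2-\frac{\beta\ell^2}{2}\Big)_+\qquad\nu_0\text{-a.s.}
\]
Moreover $I_\infty<\infty$ a.s.\ if $\beta\ell^2>4$, and $I_\infty=\infty$ a.s.\ if $\beta\ell^2\le4$.
\end{thm}

The case $\ell=1$ is a statement about the unperturbed gas. The weight of $n$ particles in the field of a frozen configuration $\ct$ is
\begin{equation}\label{:weight}
p_\ct(\x)=|\Delta(\x)|^\beta\prod_{j=1}^n e^{\beta U_\ct(x_j)},\qquad \x\in\C^n .
\end{equation}

\begin{cor}\label{c:5}
Let $n\ge1$. For $\mu$-a.e.\ $\cs$ and every $\ct$ obtained by removing $n$ points from $\cs$, the weight $p_\ct$ is integrable over $\C^n$ if and only if $\beta>4$.
\end{cor}

The threshold comes from an energy--entropy balance of Kosterlitz--Thouless type \cite{KT}. Up to scale $R$, thermal fluctuations imitate a deficit of $\ell$ charges at a given site with probability about $R^{-\beta\ell^2/2}$, and there are about $R^2$ sites. The threshold corresponds to the critical value $\gamma=2$ of Gaussian multiplicative chaos \cite{Ka}, with $\gamma=\ell\sqrt\beta$. It is also consistent with the law of large numbers of Lambert, Lebl\'e and Zeitouni \cite{LLZ} for the maximum of the potential of the finite gas. For the sine process, integrability of a random infinite product was related to multiplicative chaos by Bufetov \cite{Bu2}. In the language of ergodic theory, Theorem~\ref{t:4} says that the nonsingular action of the translations on $\nu_0$ is conservative for $\beta\ell^2\le4$ and dissipative otherwise. Transitions of this kind are known for Gaussian and Poisson actions \cite{AIM,DKR}.

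Our proofs compare a configuration with its image under a smooth map, as in the transport method of \cite{LS,BBNY}. The difficulty in that method is an error term, often called the anisotropy, which is a priori of order one on each dyadic scale. Its sum over scales would be as large as the main term $\log R$. We observe that for a stationary process this sum is a singular integral of a stationary field, so that it is bounded in $L^2$ \emph{uniformly in the number of scales}. This precision is what allows us to decide the critical case. The moments that we need are derived from the DLR equations by subharmonicity, in the spirit of \cite{A,T1}.

The paper is arranged as follows. Section~\ref{s:2} contains the definitions, and Section~\ref{s:3} the a priori estimates. Section~\ref{s:4} proves the uniform transport estimate. Theorems~\ref{t:1} and~\ref{t:2} are proved in Section~\ref{s:5}. Sections~\ref{s:6} and~\ref{s:7} give the upper and lower bounds on $I_R$, and complete the proofs of Theorems~\ref{t:3} and~\ref{t:4} and Corollary~\ref{c:5}. Section~\ref{s:8} treats existence and the relation to \eqref{:ld}; it is the only place where earlier results on the Coulomb gas are used. Section~\ref{s:9} collects remarks and questions.

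\section{Setup}\label{s:2}

Let $Q$ be the space of locally finite configurations $\cs=\sum_i\delta_{s_i}$ on $\C\cong\mathbb{R}^2$, with the vague topology. We write $\jb{\cs,g}=\sum_ig(s_i)$, $\theta_z\cs=\sum_i\delta_{s_i+z}$, and $T\cs=\sum_i\delta_{Ts_i}$ for a map $T$. The open disk of center $z$ and radius $r$ is $D_r(z)$, Lebesgue measure is $dz$, and $\jb z=1+|z|$. We fix a smooth radial probability density $k$ supported in $D_1$, and put $k_r=r^{-2}k(\cdot/r)$. Convolution with $\log|\cdot|$ is written $\log*$. Constants $C$ may depend on $\beta,\mu,\ell,k$. Constants $C_\cs$ may also depend on the configuration. The symbol $\E$ denotes expectation under $\mu$.

\begin{dfn}\label{d:pot}
Let $Q_*\subset Q$ be a Borel set that is stable under translations and under adding or removing a point. A \emph{potential} is a jointly measurable family of functions $U_\ct:\C\to[-\infty,\infty)$, $\ct\in Q_*$, such that
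\begin{itemize}
\item[(P1)] $U_\ct(z)+|z|^2/2$ is subharmonic and $\Delta U_\ct=2\pi\ct-2$;
\item[(P2)] $U_{\ct+\delta_x}=U_\ct+\log|\cdot-x|$ up to an additive constant;
\item[(P3)] $U_{\theta_z\ct}=U_\ct(\cdot-z)$ up to an additive constant.
\end{itemize}
We put $\Ut_\ct=U_\ct*k$, and fix the additive constant by $\Ut_\ct(0)=0$.
\end{dfn}

Conditions (P1) and (P3) are incompatible for the empty configuration, so every element of $Q_*$ is infinite.

\begin{dfn}\label{d:coulomb}
A translation invariant probability measure $\mu$ on $Q$ with finite intensity is a \emph{$\beta$-Coulomb process} if there is a potential with $\mu(Q_*)=1$ for which the following holds. For every disk $\Lambda$, given $\cu=\cs|_{\Lambda^c}$ and $\cs(\Lambda)=n$, the randomly labeled points in $\Lambda$ have a density on $\Lambda^n$ proportional to the weight $p_\cu$ of \eqref{:weight}.
\end{dfn}

Such a process is simple. Its reduced Campbell measure $\mu^\ell$ on $\C^\ell\times Q$ is defined by
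\[
\int G\,d\mu^\ell=\E\sum_{\x}G\Big(\x,\cs-\sum_j\delta_{x_j}\Big),
\]
where the sum is over ordered $\ell$-tuples of distinct points of $\cs$. The Palm measures are given by the disintegration $\mu^\ell=\rho_\ell(\x)\,d\x\,\mu_\x(d\ct)$. Let $\Pi_\ell\cs$ be the configuration $\cs$ without its $\ell$ points nearest to the origin. Ties have probability zero.

\begin{lem}\label{l:camp}
There is a $\sigma$-finite measure $m_\ell$ on $Q_*$ such that
\begin{equation}\label{:camp}
\mu^\ell(d\x\,d\ct)=p_\ct(\x)\,d\x\,m_\ell(d\ct).
\end{equation}
It is equivalent to the law of $\Pi_\ell\cs$ under $\mu$.
\end{lem}

\begin{proof}
Fix a disk $\Lambda$. On $\{\x\in\Lambda^\ell,\ \ct(\Lambda)=n\}$ the measure $\mu^\ell$ is a constant multiple of the joint law of the first $\ell$ labeled points in $\Lambda$ and the rest of $\cs$, restricted to $\{\cs(\Lambda)=n+\ell\}$. By Definition~\ref{d:coulomb} and (P2), the conditional density of $\x$ given $\ct$ is proportional to $p_\ct$. Thus \eqref{:camp} holds on $\Lambda^\ell\times Q$ with some measure $m_\ell$. Since $0<\int_{\Lambda^\ell}p_\ct<\infty$, this measure does not change when $\Lambda$ is enlarged.

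By \eqref{:camp}, the law of $\Pi_\ell\cs$ has density $\frac1{\ell!}\int_{D_r^\ell}p_\ct$ with respect to $m_\ell$, where $r=\dist(0,\ct)$. This density is positive a.e., because the origin is a.s.\ not a point of $\cs$.
\end{proof}

\section{Coulomb point processes and their basic properties}\label{s:3}

For $\cs\in Q_*$ put
\[
F_\cs=\nabla\Ut_\cs,\qquad e_\cs(z)=1+\int_{D_{10}(z)}|U_\cs(y)-\Ut_\cs(z)|\,dy,\qquad \Xi(\cs)=\int_\C e_\cs(z)^2\jb z^{-3}dz .
\]
By (P3), $F_\cs$ and $e_\cs$ are stationary random fields under $\mu$. Testing (P1) against a cutoff function, and writing $F_\cs=U_\cs*\nabla k$, we get
\begin{equation}\label{:local}
\cs(D_9(z))+\sup_{D_9(z)}|F_\cs|\le Ce_\cs(z).
\end{equation}

\begin{prop}\label{p:apriori}
The random variables $e_\cs(0)$ and $\Xi(\cs)$ have finite moments of all orders. Moreover, $\mu$-a.s.,
\begin{equation}\label{:growth}
\int_{D_R}|U_\cs|\,dz=O(R^2\log R)\qquad(R\to\infty).
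\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the potential seen from a particle.} For a point $x$ of $\cs$ put
\[
u_x(z)=U_{\cs-\delta_x}(x+z)-U_{\cs-\delta_x}(x),\qquad Y_x=1+\frac1\beta\log^+\!\int e^{\beta u_x(z)}\jb z^{-3}dz .
\]
By \eqref{:camp}, $\int e^{\beta U_\ct(y)}m_1(d\ct)$ equals the intensity $\rho_1$ for a.e.\ $y$. Hence, for $g\ge0$,
\[
\E\sum_xg(x)e^{\beta u_x(z)}=\iint g(x)e^{\beta U_\ct(x+z)}dx\,m_1(d\ct)=\rho_1\int g ,
\]
and therefore
\begin{equation}\label{:Y}
\E\sum_xg(x)e^{\beta Y_x}\le C\int g .
\end{equation}
Define the number $c_x$ by $U_\cs(z)=c_x+u_x(z-x)+\log|z-x|$. By (P1), $u_x(z)$ exceeds the average of $u_x$ over $D_r(z)$ by at most $r^2/4$. Taking $r=1$ and using Jensen's inequality, we obtain
\begin{equation}\label{:a}
U_\cs(z)-c_x\le C(Y_x+\log\jb{z-x})\qquad(z\in\C).
\end{equation}
Since $u_x(0)=0$, the average of $U_\cs-c_x$ over $D_r(x)$ is at least $-r^2/4+\log r-1/2$. Together with \eqref{:a} this gives
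\begin{equation}\label{:b}
r^{-2}\int_{D_r(x)}|U_\cs-c_x|\le C(Y_x+r^2)\qquad(r\ge1).
\end{equation}
Now let $x$ be a point of $\cs$ nearest to $z$, and let $r=\max(1,|z-x|)$. If $r>1$, then $U_\cs$ is superharmonic in $D_r(z)$. So in all cases $\Ut_\cs(z)\ge U_\cs*k_r(z)$, and \eqref{:b} on $D_{2r}(x)$ yields
\begin{equation}\label{:c}
\Ut_\cs(z)-c_x\ge-C(Y_x+|z-x|^2)\qquad(x\text{ nearest to }z).
\end{equation}

\emph{Step 2: growth at infinity.} By \eqref{:Y} with $g=\jb\cdot^{-3}$, we have a.s.\ $Y_x\le C_\cs\log(2+|x|)$ for all points $x$. From $\Ut_\cs(0)=0$ and \eqref{:a} it follows that $c_x\ge-C_\cs\log(2+|x|)$. Hence \eqref{:a} for one fixed $x$, and \eqref{:c}, give
\begin{equation}\label{:d}
U_\cs(z)\le C_\cs\log(2+|z|),\qquad \Ut_\cs(z)\ge-C_\cs\log(2+|z|)-C\dist(z,\cs)^2 .
\end{equation}
By the ergodic theorem, $R^{-2}\sum_i\delta_{s_i/R}$ converges vaguely, a.s., to a random multiple of Lebesgue measure. The multiple is positive because $\cs$ is nonempty. Therefore $\dist(z,\cs)=o(|z|)$.

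\emph{Step 3: a minimum principle.} By Step 2, the smooth function $\Ut_\cs(z)+|z|^2/4$ tends to $+\infty$. Let $z_*$ be a minimum point. The Laplacian of this function is $2\pi\,\cs*k-1$ and is nonnegative at $z_*$. So a point $x$ of $\cs$ nearest to $z_*$ satisfies $|x-z_*|<1$. By minimality, \eqref{:a} and \eqref{:c},
\[
|z_*|^2/4\le\Ut_\cs(0)-\Ut_\cs(z_*)\le C(Y_x+\log\jb x).
\]
As $Y_x\ge1$, we conclude that a.s.\ some point $x$ satisfies $|x|^2\le C_0Y_x$, with $C_0$ deterministic. Let $Y_*$ be the largest value of $Y_x$ among such points. Then
\[
e^{\beta Y_*/2}\le\sum_xe^{\beta Y_x}e^{-\beta|x|^2/(2C_0)},
\]
and the right side is integrable by \eqref{:Y}.

Applying \eqref{:b} to such a point, with $r=|x|+10$, gives $e_\cs(0)\le CY_*^2$. This proves the claim for $e_\cs(0)$, and the claim for $\Xi$ follows from Minkowski's inequality. We also have $\dist(0,\cs)^2\le C_0Y_*$. By stationarity and the Borel--Cantelli lemma on $\mathbb{Z}^2$, a.s.\ $\dist(z,\cs)^2\le C_\cs\log(2+|z|)$ for all $z$. By \eqref{:d} there is then $M=O(\log R)$ with $U_\cs\le M$ and $\Ut_\cs\ge-M$ on $D_{R+2}$. So $\int_{D_R}(M-U_\cs)\le\int_{D_{R+1}}(M-\Ut_\cs)\le CMR^2$, which gives \eqref{:growth}.
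\end{proof}

For $\phi\in C_c^\infty(\C)$ we use the centered linear statistic
\begin{equation}\label{:X}
X_\cs(\phi)=\jb{\cs,\phi*k}-\frac1\pi\int\phi=-\frac1{2\pi}\int F_\cs\cdot\nabla\phi=\frac1{2\pi}\int\Ut_\cs\,\Delta\phi .
\end{equation}

\begin{lem}\label{l:slow}
If $g\in C_c^\infty(\C)$ and $|\nabla g(z)|\le\jb z^{-3}$, then $|\jb{\cs,g}-\frac1\pi\int g|\le C\,\Xi(\cs)$.
\end{lem}

\begin{proof}
We have $|\jb{\cs,g-g*k}|\le C\sum_i\jb{s_i}^{-3}$ and $|X_\cs(g)|\le\int|F_\cs|\jb z^{-3}dz$. Now use \eqref{:local}.
\end{proof}

\section{Uniform estimates for transports and variances}\label{s:4}

Let $T$ be a diffeomorphism of $\C$ that is the identity outside a compact subset of a disk $\Lambda$. For a simple $\cs\in Q_*$ with points $\x=(x_1,\dots,x_n)$ in $\Lambda$, and $\cu=\cs|_{\Lambda^c}$, define the cost $W_T(\cs)$ by
\[
e^{-W_T(\cs)}=\frac{p_\cu(Tx_1,\dots,Tx_n)}{p_\cu(\x)}\prod_{i}\det\nabla T(x_i).
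\]
By (P2) it does not depend on $\Lambda$. A change of variables in Definition~\ref{d:coulomb} gives
\begin{equation}\label{:cov}
\E\big[G(T\cs)e^{-W_T(\cs)}\big]=\E\,G(\cs)\qquad(G\ge0).
\end{equation}

For real $\phi\in C_c^\infty(\C)$ put
\[
\|\phi\|_*=\|\Delta\phi\|_{L^1}+\sum_{j=1}^3\sup_z\jb z^j|\nabla^j\phi(z)| ,
\]
where derivatives are measured in operator norm. Call $\phi$ \emph{admissible} if $|\nabla\phi|\le1$ and $|\nabla^2\phi|\le1$. In that case $T_\phi=\mathrm{id}+\frac12\nabla\phi$ is a diffeomorphism. The constants in the next proposition do not depend on the size of the support of $\phi$.

\begin{prop}\label{p:transport}
Let $a>0$. For each admissible $\phi$ with $\|\phi\|_*\le a$ there is a function $A_\phi$ such that, for all simple $\cs\in Q_*$,
\begin{equation}\label{:transport}
W_{T_\phi}(\cs)\le\beta X_\cs(\phi)+\frac\beta{4\pi}\|\nabla\phi\|_{L^2}^2+A_\phi(\cs),
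\end{equation}
and the following hold.

\textup{(1)} $\E A_\phi^2\le C_a$.

\textup{(2)} For $\mu$-a.e.\ $\cs$, $A_\phi(\Pi_\ell\cs)\le A_\phi(\cs)+C_{a,\cs}$ for all such $\phi$.
\end{prop}

\begin{proof}
Write $v=\frac12\nabla\phi$, $T=\mathrm{id}+v$, $J=\det\nabla T$, $F=F_\cs$ and $e=e_\cs$. Thus $|v|\le\frac12$, $|\nabla v|\le\frac12$ and $|\nabla^jv|\le a\jb z^{-j-1}$ for $j=0,1,2$. The implied constants below depend on $a$, but not on $\phi$ or $\cs$.

\emph{Step 1: reduction to a trial field.} Let $V=\log*k*k-\log|\cdot|$. This function vanishes outside $D_2$, and $|\nabla^jV(z)|\le C|z|^{-j}$ for $j=1,2$. Put $\varrho=(T\cs-\cs)*k$, a compactly supported function of integral zero. Choose $\Lambda$ to contain the $3$-neighborhood of the support of $v$. Substitute $\log|\cdot|=\log*k*k-V$ in $p_\cu$, and use that $U_\cu+|z|^2/2$ is harmonic in $\Lambda$. This gives
\begin{align}
W_T(\cs)&=\beta H+\beta\sum_{i<j}\{V(Ts_i-Ts_j)-V(s_i-s_j)\}-\sum_i\log J(s_i),\label{:split}\\
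H&=-\int\Ut_\cs\,\varrho+\frac1{4\pi}\int|\nabla\log*\varrho|^2 .\notag
\end{align}
Suppose that $\widehat F$ is a smooth field, equal to $F$ outside a compact set, with
\begin{equation}\label{:div}
\dv\widehat F=2\pi\,(T\cs)*k-2 .
\end{equation}
Then $\dv(\widehat F-F)=2\pi\varrho$, so $\nabla\log*\varrho$ is the orthogonal projection of $\widehat F-F$ onto gradient fields. Also $-\int\Ut_\cs\varrho=\frac1{2\pi}\int F\cdot(\widehat F-F)$. Hence
\begin{equation}\label{:trial}
H\le\frac1{4\pi}\int\big(|\widehat F|^2-|F|^2\big)=\frac1{4\pi}\int\big(|\widehat F\circ T|^2J-|F|^2\big).
\end{equation}

\emph{Step 2: the trial field.} For $0\le u\le1$ consider the diffeomorphisms
\[
T_u(y)=y+uv(y),\qquad S_{i,u}(y)=y+(1-u)v(y)+uv(s_i).
\]
Their inverses are $2$-Lipschitz. For a scalar or vector density $f$, let $S_*f=(f/\det\nabla S)\circ S^{-1}$ denote its componentwise push-forward by $S$. Define
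\begin{gather*}
F^0\circ T=\frac{(\nabla T)F}J,\qquad B=-2\int_0^1(T_u)_*v\,du,\\
N_i=2\pi\int_0^1(S_{i,u})_*\big[(v-v(s_i))\,k(\cdot-s_i)\big]\,du .
\end{gather*}
The Piola identity and the continuity equation give
\begin{gather*}
\dv F^0=T_*(2\pi\,\cs*k-2),\qquad \dv B=2(T_*1-1),\\
\dv N_i=2\pi\big\{k(\cdot-Ts_i)-T_*[k(\cdot-s_i)]\big\}.
\end{gather*}
Therefore $\widehat F=F^0+B+\sum_iN_i$ satisfies \eqref{:div}. It equals $F$ outside a compact set.

\emph{Step 3: expansion.} We have $J=1+\dv v+O(\jb z^{-4})$, and so
\[
F^0(Tz)=F+(\nabla v)F-(\dv v)F+O(\jb z^{-4}e),
\]
where the right side is evaluated at $z$. Since $|T_u^{-1}Tz-z|\le2|v(z)|$,
\[
B(Tz)=-2v(z)+O(\jb z^{-3}).
\]
The point $y=S_{i,u}^{-1}Tz$ satisfies $|y-z|\le1$, so $N_i(Tz)=0$ unless $|z-s_i|<2$. In that case $|y-z|\le2|v(s_i)-v(z)|=O(\jb z^{-2})$, whence
\[
N_i(Tz)=2\pi\,k(z-s_i)\,\nabla v(z)(z-s_i)+O(\jb z^{-3}).
\]
Put $q(z)=\sum_ik(z-s_i)(z-s_i)$. By \eqref{:local}, and because $|v||\nabla v|=O(\jb z^{-3})$,
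\begin{align*}
|\widehat F\circ T|^2J-|F|^2={}&-4v\cdot F+4|v|^2\\
&+2F\cdot(\nabla v)F-|F|^2\dv v+4\pi F\cdot(\nabla v)q+O(\jb z^{-3}e^2).
\end{align*}
By \eqref{:X}, the first two terms contribute $X_\cs(\phi)+\frac1{4\pi}\|\nabla\phi\|_{L^2}^2$ to \eqref{:trial}.

We turn to the sums in \eqref{:split}. Let $d=s_i-s_j$ and $d'=Ts_i-Ts_j$. Then $|d'-d|\le|d|/2$, so only pairs with $|d|<4$ contribute. For these, $d'-d=\nabla v(s_i)d+O(\jb{s_i}^{-3}|d|^2)$, and the bounds on $V$ give
\[
V(d')-V(d)=\nabla V(d)\cdot\nabla v(s_i)d+O(\jb{s_i}^{-3}).
\]
Also $\log J(s_i)=\tr\nabla v(s_i)+O(\jb{s_i}^{-4})$. In both formulas we may replace $\nabla v(s_i)$ by $\int k(z-s_i)\nabla v(z)dz$, at the cost of another $O(\jb{s_i}^{-3})$. By \eqref{:local}, all the errors sum to $O(\Xi(\cs))$. Thus \eqref{:transport} holds with
\begin{equation}\label{:A}
A_\phi(\cs)=\int\tau_\cs(z)[\nabla v(z)]\,dz+C_a\,\Xi(\cs),
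\end{equation}
where $\tau_\cs(z)$ is the following linear form in a $2\times2$ matrix $M$:
\begin{align*}
\tau_\cs(z)[M]={}&\frac\beta{4\pi}\big(2F\cdot MF-|F|^2\tr M+4\pi F\cdot Mq\big)(z)\\
&+\sum_ik(z-s_i)\Big(\frac\beta2\sum_{j\ne i}\nabla V(s_i-s_j)\cdot M(s_i-s_j)-\tr M\Big).
\end{align*}

\emph{Step 4: the uniform bound.} The field $\tau_\cs$ is stationary and $|\tau_\cs|\le Ce_\cs^2$. By Proposition~\ref{p:apriori}, each component $\tau$ of it is square integrable. Let $\sigma$ be the spectral measure of $\tau$, including the atom at $0$ due to its mean. Its total mass is $\E\tau(0)^2$. Then
\[
\E\Big|\int\tau\,\partial_i\partial_j\phi\Big|^2=\int|\xi_i\xi_j\widehat\phi(\xi)|^2\sigma(d\xi)\le\|\Delta\phi\|_{L^1}^2\,\E\tau(0)^2 .
\]
Together with $\E\,\Xi^2<\infty$, this proves (1).

For (2) let $\ct=\Pi_\ell\cs$. On a bounded set, $\tau_\ct,\tau_\cs$ and $e_\ct$ are bounded. For large $|z|$ the two configurations agree near $z$, and (P2) gives $F_\ct-F_\cs=O(1/|z|)$ and $e_\ct\le Ce_\cs$. Hence $|\tau_\ct-\tau_\cs|\le C_\cs e_\cs\jb z^{-1}$ everywhere. As $|\nabla v|\le a\jb z^{-2}$, claim (2) follows from \eqref{:A} whenever $\Xi(\cs)<\infty$.
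\end{proof}

\begin{cor}\label{c:var}
For all real $\phi\in C_c^\infty(\C)$, all $R\ge1$ and all $z$,
\begin{gather}
\big(\E X_\cs(\phi)^2\big)^{1/2}\le C\big(\|\phi\|_*+\|\nabla\phi\|_{L^2}\big),\label{:var}\\
\E|\nabla(\Ut_\cs*k_R)(z)|\le C/R .\label{:grad}
\end{gather}
\end{cor}

\begin{proof}
By homogeneity assume $\|\phi\|_*+\|\nabla\phi\|_{L^2}=1$. Then $\phi$ is admissible. By \eqref{:cov}, $\E e^{-W_{T_\phi}}=1$, so the negative part of $W_{T_\phi}$ has second moment at most $2$. Proposition~\ref{p:transport} now bounds the negative part of $X_\cs(\phi)$ in $L^2$. Repeating this for $-\phi$ gives \eqref{:var}.

For \eqref{:grad} we may take $z=0$. With $\psi_i=\partial_i\log*(k-k_2)\in C_c^\infty$,
\[
\partial_i(\Ut_\cs*k_{2r}-\Ut_\cs*k_r)(0)=r^{-1}X_\cs(\psi_i(\cdot/r)).
\]
By \eqref{:var} this has $L^2$ norm at most $C/r$ for $r\ge1$. Sum over $r=2^jR$, $j\ge0$, and note that $\nabla(\Ut_\cs*k_r)(0)\to0$ a.s.\ by \eqref{:growth}.
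\end{proof}

We shall use one family of test functions. For $R\ge b\ge1$ put
\[
\phi_R=\log*(k_R-k_b),\qquad h_R(\cs)=X_\cs(\phi_R)=\Ut_\cs*k_R(0)-\Ut_\cs*k_b(0).
\]
The function $\phi_R$ is radial and vanishes outside $D_R$. It satisfies $\|\Delta\phi_R\|_{L^1}\le4\pi$ and $|\nabla^j\phi_R(z)|\le C(b+|z|)^{-j}$ for $j=1,2,3$, with $C$ independent of $b$ and $R$. So $\|\phi_R\|_*$ is bounded. We fix $b$ so large that all the functions $\pm\ell\phi_R$ are admissible. By Newton's theorem,
\begin{equation}\label{:newton}
\nabla\phi_R(z)=-\alpha_R(z)\frac z{|z|^2},\qquad \alpha_R(z)=\int_{D_{|z|}}(k_b-k_R)\in[0,1],
\end{equation}
and $\alpha_R(z)=1-O(|z|^2/R^2)$ for $b\le|z|\le R$. Also $\phi_R=\log R+O(1)$ on each bounded set. It follows that, as $R\to\infty$,
\begin{gather}
\|\nabla\phi_R\|_{L^2}^2=2\pi\log R+O(1),\qquad \E h_R^2\le C\log R,\label{:h1}\\
|h_R(\Pi_n\cs)-h_R(\cs)+n\log R|\le C_{n,\cs}.\label{:h2}
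\end{gather}

Almost sure statements will be made along the sequences $R_j=\exp((1+\eps)^j)$, where $\eps>0$. Since $\sum_j1/\log R_j<\infty$, we have
\begin{equation}\label{:sparse}
h_{R_j}=o(\log R_j)\quad\text{and}\quad\eta_{R_j}=o(\log R_j)\qquad\mu\text{-a.s.},
\end{equation}
for any family of random variables with $\sup_R\E|\eta_R|<\infty$.

\section{Absolute continuity and singularity of Palm measures}\label{s:5}

\begin{lem}\label{l:palm}
The function $Z(\x)=\int\prod_je^{\beta U_\ct(x_j)}m_\ell(d\ct)$ is finite, positive and continuous on $\C^\ell$, and $\rho_\ell=|\Delta|^\beta Z$ is bounded. The formula
\begin{equation}\label{:palm}
\mu_\x(d\ct)=Z(\x)^{-1}\prod_{j=1}^\ell e^{\beta U_\ct(x_j)}\,m_\ell(d\ct)
\end{equation}
defines a version of the Palm measures that is continuous in total variation.
\end{lem}

\begin{proof}
Fix $r$ and consider the annuli $K_j=\{r+2j<|y|<r+2j+1\}$, $1\le j\le\ell$. The function $\exp(\beta U_\ct+\beta|z|^2/2)$ is continuous and subharmonic, so $\sup_{D_r}e^{\beta U_\ct}\le C_r\int_{K_j}e^{\beta U_\ct}$. On $K=K_1\times\dots\times K_\ell$ we have $|\Delta|\ge1$. Therefore
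\[
\sup_{\x\in D_r^\ell}\prod_je^{\beta U_\ct(x_j)}\le C_r\int_Kp_\ct(\y)\,d\y .
\]
The right side is $m_\ell$-integrable, because $\mu^\ell(K\times Q)<\infty$ by \eqref{:local} and Proposition~\ref{p:apriori}. Finiteness and both continuity statements follow by dominated convergence, once $Z>0$ is known. Positivity holds because $m_\ell$-a.e.\ $\ct$ has no point at $x_1,\dots,x_\ell$. The identification of $\rho_\ell$ and $\mu_\x$ is \eqref{:camp}.

Finally, the sub-mean value inequality in each variable gives $p_\ct(\x)\le C\int_{\prod_jD_1(x_j)}p_\ct$. Hence $\rho_\ell\le C\,\E\,\cs(D_1)^\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
By \eqref{:palm} and Lemma~\ref{l:camp}, every Palm measure of order $n$ is equivalent to the law of $\Pi_n\cs$. By \eqref{:h2} and \eqref{:sparse}, that law is carried by the set where $h_{R_j}/\log R_j\to-n$. These sets are disjoint for $n=0,1,2,\dots$.
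\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
In view of \eqref{:palm} it suffices to compute $U_\ct(x)-U_\ct(y)$ when $x,y$ are not points of $\ct$. Let $g=\log|\cdot-x|-\log|\cdot-y|$, and take $R$ large. Applying (P1) to $\chi_Rg$, we find
\[
\jb{\ct,\chi_Rg}-\frac1\pi\int\chi_Rg=U_\ct(x)-U_\ct(y)+\frac1{2\pi}\int U_\ct\,(2\nabla\chi_R\cdot\nabla g+g\Delta\chi_R).
\]
The last term is $O(R^{-3}\int_{D_R}|U_\ct|)$. It tends to zero for $m_\ell$-a.e.\ $\ct$, by \eqref{:growth}, (P2) and Lemma~\ref{l:camp}. The function $\frac1\pi\log*\chi_R$ is radial with Laplacian $2$ on $D_{R/2}$, so $\frac1\pi\int\chi_Rg=(|x|^2-|y|^2)/2$. This gives the stated formula.
\end{proof}

Translation invariance of $\mu^\ell$ and continuity show that $Z(z,\dots,z)$ is constant, and that $\nu_z$ is the image of $\nu_0$ under $\theta_z$. Hence
\begin{equation}\label{:L}
L_z(\ct):=\frac{d\nu_z}{d\nu_0}(\ct)=e^{\beta\ell(U_\ct(z)-U_\ct(0))} .
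\end{equation}
We also need the analogue of \eqref{:cov} for $\nu_y$. For $T$ as in Section~\ref{s:4} put
\[
P_T(\ct;y)=\sum_i\log\frac{|y-Tt_i|}{|y-t_i|}.
\]

\begin{lem}\label{l:star}
For every $y\in\C$,
\[
\int\exp\{-W_T(\ct)+\beta\ell P_T(\ct;y)\}\,\nu_y(d\ct)=1 .
\]
\end{lem}

\begin{proof}
Take a disk $\Lambda$ containing $y$ and the support of $T-\mathrm{id}$. Definition~\ref{d:coulomb} shows the following for a.e.\ $\x\in\Lambda^\ell$. Under $\mu_\x$, given $\cu=\ct|_{\Lambda^c}$ and $\ct(\Lambda)=n$, the points in $\Lambda$ have density proportional to $p_\cu(\mathbf z)\prod_{i,j}|x_j-z_i|^\beta$ on $\Lambda^n$. Both $\mu_\x$ and these conditional laws are continuous in $\x$ in total variation. So the statement also holds for $\x=(y,\dots,y)$. Now change variables by $T$.
\end{proof}

If $T=T_{\pm\ell\phi_R}$, then $T$ preserves $D_R$ and fixes its complement pointwise. Therefore
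\begin{equation}\label{:far}
|P_T(\ct;y)|\le\Gamma_R(\ct):=\frac\ell{2R}\sum_i|\nabla\phi_R(t_i)|\quad\text{for }|y|\ge2R,\qquad\sup_R\E\,\Gamma_R<\infty .
\end{equation}

\section{Localization of the missing particles}\label{s:6}

In this section and the next we fix $\ell\ge1$ and write
\[
\kappa=\beta\ell^2/2,\qquad\Pi=\Pi_\ell .
\]
Recall that $\nu_0$ is equivalent to the law of $\Pi\cs$. To test for a deficit at the origin, we pull the particles inwards and measure the gain in weight.

\begin{prop}\label{p:upper}
We have $\limsup_{R\to\infty}\log I_R/\log R\le(2-\kappa)_+$, $\nu_0$-a.s. If $\kappa>2$, then $I_\infty<\infty$, $\nu_0$-a.s.
\end{prop}

\begin{proof}
Fix $0<\eps<\kappa$, and let
\[
G_R=\big\{\ct:\ -W_{T_{\ell\phi_R}}(\ct)-\beta\ell\,\Gamma_R(\ct)\ge(\kappa-\eps)\log R\big\}.
\]
Lemma~\ref{l:star}, \eqref{:far} and Markov's inequality give
\begin{equation}\label{:false}
\nu_y(G_R)\le R^{-(\kappa-\eps)}\qquad(|y|\ge2R).
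\end{equation}
On the other hand, apply Proposition~\ref{p:transport} to $\Pi\cs$. By \eqref{:h1} and \eqref{:h2},
\begin{align*}
W_{T_{\ell\phi_R}}(\Pi\cs)&\le\beta\ell\,\{h_R(\cs)-\ell\log R\}+\kappa\log R+A_{\ell\phi_R}(\cs)+C_\cs\\
&=-\kappa\log R+\beta\ell h_R(\cs)+A_{\ell\phi_R}(\cs)+C_\cs .
\end{align*}
Also $\Gamma_R(\Pi\cs)\le\Gamma_R(\cs)$. By \eqref{:sparse}, a.s.\ $\Pi\cs\in G_{R_j}$ for all large $j$. Thus the sets $\mathcal G_n=\bigcap_{j\ge n}G_{R_j}$ satisfy $\nu_0(\mathcal G_n)\uparrow1$.

Put $\kappa'=(\kappa-\eps)/(1+\eps)$. For $|y|\ge2R_n$ choose $j$ with $2R_j\le|y|<2R_{j+1}$. Then \eqref{:false} gives $\nu_y(\mathcal G_n)\le(|y|/2)^{-\kappa'}$. Consequently
\[
\int_{\mathcal G_n}I_R\,d\nu_0=\int_{D_R}\nu_y(\mathcal G_n)\,dy\le C_{n,\eps}\int_{D_R}\jb y^{-\kappa'}dy .
\]
If $\kappa>2$, choose $\eps$ so that $\kappa'>2$. Then $I_\infty$ is finite a.s.\ on each $\mathcal G_n$. In general, Markov's inequality and the Borel--Cantelli lemma along $R=2^m$, together with the monotonicity of $I_R$, bound the upper limit by $(2-\kappa')_+$ on $\mathcal G_n$. Let $n\to\infty$ and then $\eps\to0$.
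\end{proof}

\section{Delocalization and the critical case}\label{s:7}

\subsection{A lower bound for the integrated likelihood ratio}

We compare all the measures $\nu_z$, $z\in D_R$, with one auxiliary measure, as in converse theorems of information theory \cite{PPV}. In the auxiliary measure the deficit is placed outside $D_R$ and spread over a disk of radius $R$.

\begin{prop}\label{p:lower}
For $\mu$-a.e.\ $\cs$ and all large $R$,
\begin{equation}\label{:lower}
\log I_{2R}(\Pi\cs)\ge(2-\kappa)\log R+\beta\ell\,h_R(\cs)-\xi_R(\cs),
\end{equation}
where the random variables $\xi_R\ge0$ are tight and $\xi_{R_j}=o(\log R_j)$ a.s.
\end{prop}

\begin{proof}
\emph{Step 1: the comparison.} Let $T^w=T_{-\ell\phi_R(\cdot-w)}$, a map which pushes particles away from $w$. Put
\[
S_w(\ct)=-W_{T^w}(\ct)+\beta\ell P_{T^w}(\ct;w)+\beta\ell\,\{U_\ct(w)-U_\ct(0)\}.
\]
By Lemma~\ref{l:star} and \eqref{:L}, $\omega=e^{S_{4R}}\nu_0$ is a probability measure, and
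\[
\frac{d\omega}{d\nu_z}(\ct)=\exp S_{4R-z}(\theta_{-z}\ct).
\]
For $z\in D_R$ we have $I_{2R}(\theta_{-z}\ct)\ge I_R(\ct)/L_z(\ct)$. Hence
\[
\int_{D_R}dz\int\frac{e^{S_{4R-z}}}{I_{2R}}\,d\nu_0=\int_{D_R}dz\int\frac{\omega(d\ct)}{I_{2R}(\theta_{-z}\ct)}\le\int\omega(d\ct)\int_{D_R}\frac{L_z(\ct)}{I_R(\ct)}\,dz=1 .
\]
So there is a deterministic $w=w_R$, with $3R\le|w|\le5R$, such that
\[
\gamma_R=2\log R+S_w-\log I_{2R}\qquad\text{satisfies}\qquad\int e^{\gamma_R}d\nu_0\le1 .
\]
Under $\nu_0$ the positive parts $\gamma_R^+$ are tight, and $\gamma_{R_j}^+=o(\log R_j)$ a.s. By absolute continuity the same holds for $\gamma_R^+(\Pi\cs)$ under $\mu$.

\emph{Step 2: the size of $S_w$.} In this step $\mathcal O(1)$ denotes a quantity bounded in absolute value by $\eta_R(\cs)+C_\cs$, where $\sup_R\E\eta_R<\infty$. Such a bound is tight, and is $o(\log R_j)$ along $R_j$ by \eqref{:sparse}. It remains to prove
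\begin{equation}\label{:S}
S_w(\Pi\cs)\ge\beta\ell\,h_R(\cs)-\kappa\log R+\mathcal O(1).
\end{equation}
Write $T=T^w$ and $\ct=\Pi\cs=\cs-\sum_j\delta_{x_j}$. Take $R>\max_j|x_j|$, so that $|x_j-w|\ge2R$.

The map $T$ fixes each $x_j$, so $W_T(\ct)=W_T(\cs)+\beta\sum_jP_T(\ct;x_j)$. By \eqref{:far} and stationarity the sum is $\mathcal O(1)$. Proposition~\ref{p:transport}, applied to $\theta_{-w}\cs$, and \eqref{:h1} then give
\begin{equation}\label{:S1}
-W_T(\ct)\ge\beta\ell\,h_R(\theta_{-w}\cs)-\kappa\log R+\mathcal O(1).
\end{equation}

By \eqref{:newton}, $T(w+z)=w+(1+g(z))z$, where $g(z)=\ell\alpha_R(z)/(2|z|^2)$. The function $g$ is smooth and supported in $D_R$, with $0\le g\le C\jb z^{-2}$ and $|\nabla g|\le C\jb z^{-3}$. Moreover $\frac1\pi\int\log(1+g)=\ell\log R+O(1)$. By Lemma~\ref{l:slow},
\begin{equation}\label{:S2}
P_T(\ct;w)=\jb{\theta_{-w}\cs,\log(1+g)}=\ell\log R+\mathcal O(1).
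\end{equation}
By (P2),
\begin{equation}\label{:S3}
U_\ct(w)-U_\ct(0)=U_\cs(w)-U_\cs(0)-\ell\log R+\mathcal O(1).
\end{equation}

Finally, the field $U_\cs-\Ut_\cs*k_b$ is stationary, and it is integrable by Proposition~\ref{p:apriori} and \eqref{:local}. By \eqref{:grad}, $\E|\Ut_\cs*k_R(w)-\Ut_\cs*k_R(0)|\le C$. Therefore
\begin{equation}\label{:S4}
h_R(\theta_{-w}\cs)+U_\cs(w)-U_\cs(0)=h_R(\cs)+\mathcal O(1).
\end{equation}
Combining \eqref{:S1}--\eqref{:S4} gives \eqref{:S}.
\end{proof}

\subsection{The critical case}

When $\kappa=2$, the leading term of \eqref{:lower} vanishes. The divergence of $I_R$ then comes from the fluctuations of $h_R$.

\begin{lem}\label{l:anti}
Let $\mathcal B\subset Q_*$ be a Borel set that is invariant under all the maps $T_\phi$, with $\mu(\mathcal B)>0$. Then
\[
\liminf_{R\to\infty}\mu\big(\mathcal B\cap\{h_R\ge\sqrt{\log R}\}\big)>0 .
\]
\end{lem}

\begin{proof}
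Put $\lambda=\sqrt{\log R}$. By \eqref{:h1} we can choose $K$ such that $\mu(h_R<-(K-2)\lambda)\le\mu(\mathcal B)/4$ for all large $R$. Let $T=T_{K\phi_R/\lambda}$. By Proposition~\ref{p:transport} and \eqref{:h1}, the positive part of $W_T$ is bounded in $L^2$ as $R\to\infty$. Choose $M$ such that $\mu(W_T>M)\le\mu(\mathcal B)/4$ for all large $R$.

Taylor's formula gives
\[
(\phi_R*k)(Tz)-(\phi_R*k)(z)=\frac K{2\lambda}|\nabla\phi_R(z)|^2+O(\jb z^{-3}).
\]
The gradient of $|\nabla\phi_R|^2$ is $O(\jb z^{-3})$. Hence Lemma~\ref{l:slow} and \eqref{:h1} show that
\[
h_R(T\cs)=h_R(\cs)+K\lambda+O(\Xi(\cs)).
\]
For large $R$, the last term exceeds $\lambda$ in absolute value with probability at most $\mu(\mathcal B)/4$. Now \eqref{:cov} and the invariance of $\mathcal B$ give
\[
\mu(\mathcal B\cap\{h_R\ge\lambda\})=\E\big[\ind_{\mathcal B}(\cs)\,\ind_{\{h_R(T\cs)\ge\lambda\}}\,e^{-W_T(\cs)}\big]\ge e^{-M}\mu(\mathcal B)/4 .\qedhere
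\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t:4}]
The upper bound, and the finiteness for $\kappa>2$, are Proposition~\ref{p:upper}. Since $I_R$ is positive and increasing, the lower limit of $\log I_R/\log R$ is nonnegative. If $\kappa<2$, then Proposition~\ref{p:lower}, \eqref{:sparse} and monotonicity show that it is at least $(2-\kappa)/(1+\eps)$ for each $\eps>0$. This proves the formula for the limit, and the divergence for $\kappa<2$.

Let $\kappa=2$. By (P2) and \eqref{:L}, the event $\{I_\infty(\Pi\cs)<\infty\}$ agrees a.s.\ with
\begin{equation}\label{:B}
\mathcal B=\Big\{\cs\in Q_*:\ \int e^{\beta\ell U_\cs(z)}\jb z^{-\beta\ell^2}dz<\infty\Big\}.
\end{equation}
Moving finitely many points changes $U_\cs$ by a function that is bounded near infinity. So $\mathcal B$ is invariant under every $T_\phi$. On $\mathcal B$, \eqref{:lower} gives $\beta\ell h_R\le\log I_\infty(\Pi\cs)+\xi_R$. By tightness, $\mu(\mathcal B\cap\{h_R\ge\sqrt{\log R}\})\to0$. Lemma~\ref{l:anti} forces $\mu(\mathcal B)=0$.
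\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
Note that $\theta_{-\zeta}\ct$ has the law of $\Pi\cs$ and is independent of $\zeta$.

(1) By (P1), $e^{\beta\ell U_\ct(z)}\le C\int_{D_1(z)}e^{\beta\ell U_\ct}$. So Theorem~\ref{t:4} implies that a.s.\ $U_\ct(z)\to-\infty$ as $|z|\to\infty$. On the translation invariant set of configurations with this property, let $c(\ct)$ be the lexicographically smallest maximum point of $U_\ct$. By (P3), $c(\theta_z\ct)=c(\ct)+z$. Thus $c(\ct)-\zeta$ has the law of $c(\Pi\cs)$, whatever $R$ is.

(2) First suppose that, given $\zeta$, the configuration $\ct$ has law $\nu_\zeta$. The posterior law $\pi_\ct$ of $\zeta$ then has density $L_z(\ct)/I_R(\ct)$ on $D_R$. For any estimator $c$ and any $\delta>0$, we distinguish whether or not $\pi_\ct(D_M(c(\ct)))\le\delta$, and obtain
\[
\Prob(|c(\ct)-\zeta|<M)\le\delta+\Prob\big(\pi_\ct(D_{2M}(\zeta))>\delta\big).
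\]
If $|\zeta|<R-r$, then $\pi_\ct(D_{2M}(\zeta))\le(I_{2M}/I_r)(\theta_{-\zeta}\ct)$. Hence
\[
\limsup_{R\to\infty}\,\sup_c\,\Prob(|c(\ct)-\zeta|<M)\le\delta+\nu_0(I_{2M}/I_r>\delta).
\]
Let $r\to\infty$, using $I_\infty=\infty$, and then let $\delta\to0$.

In the model of the theorem, the law of $(\zeta,\ct)$ has density $f(\theta_{-\zeta}\ct)$ with respect to the law just treated, where $f$ is the density of the law of $\Pi\cs$ with respect to $\nu_0$. The distribution of this density does not depend on $R$. It is therefore uniformly integrable, and the conclusion carries over.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:5}]
By Theorem~\ref{t:4} with $\ell=1$, written as in \eqref{:B}, the integral $\int e^{\beta U_\cs}\jb z^{-\beta}dz$ is a.s.\ finite if $\beta>4$ and a.s.\ infinite otherwise. By (P2), the same holds for $\int e^{\beta U_\ct}\jb z^{\beta(n-1)}dz$. If this integral is finite, then $p_\ct$ is integrable, because $|x_i-x_j|\le\jb{x_i}\jb{x_j}$. If it is infinite, then $\int p_\ct(\x)dx_1=\infty$ for a.e.\ $(x_2,\dots,x_n)$.
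\end{proof}

\section{Existence and strict Coulomb point processes}\label{s:8}

Following \cite{OS}, a translation invariant process $\mu$ on $\C$ with finite intensity is a strict Coulomb point process if the limit \eqref{:ld} exists in $L^1(D\times Q,\mu^1)$ for every disk $D$, and
\begin{equation}\label{:ibp}
-\int\nabla_xG\,d\mu^1=\int G\,\mathsf d\,d\mu^1\qquad\text{for all }G\in C_c^\infty(\C)\otimes C_b(Q).
\end{equation}
This notion is invariant under dilations. If the density $\lim_r\cs(D_r)/(\pi r^2)$ is a.s.\ a positive constant, as it is for a nonempty ergodic process, we may therefore normalize it to $1/\pi$.

\begin{thm}\label{t:strict}
For every $\beta>0$ there exists a $\beta$-Coulomb process. A point process is a $\beta$-Coulomb process if and only if it is a strict Coulomb point process with almost sure density $1/\pi$.
\end{thm}

We first construct potentials; related stationary fields are studied in \cite{SWY}. Call $\ct$ \emph{equidistributed} if $R^{-2}\sum_i\delta_{t_i/R}\to dz/\pi$ vaguely. By the ergodic theorem, a stationary process of a.s.\ density $1/\pi$ is a.s.\ equidistributed. Given a sequence $r_n\to\infty$, put
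\[
f_n(z)=\sum_i\frac{\chi_{r_n}(z-t_i)}{z-t_i},\qquad a_n=\sum_{t_i\ne0}\frac{\chi_{r_n}(t_i)}{t_i},\qquad b_n=\sum_{t_i\ne0}\frac{\chi_{r_n}(t_i)}{t_i^2}.
\]
Let $Q_*$ be the set of equidistributed $\ct$ for which $f_n$ converges at every point outside $\ct$. It is stable under translations and finite modifications.

\begin{lem}\label{l:canon}
For an equidistributed $\ct$, the following are equivalent: $\ct\in Q_*$; $f_n$ converges at two distinct points outside $\ct$; both $a_n$ and $b_n$ converge. On $Q_*$, the formula
\begin{equation}\label{:canon}
U_\ct(z)=\lim_{n\to\infty}\sum_i\chi_{r_n}(t_i)\log\Big|1-\frac z{t_i}\Big|-\frac{|z|^2}2+\mathrm{const}
\end{equation}
defines a potential with $2\partial_zU_\ct=\lim_nf_n$. A term with $t_i=0$ is read as $\log|z|$.
\end{lem}

\begin{proof}
By equidistribution,
\[
\sum_i\frac{\chi_{r_n}(t_i-z)-\chi_{r_n}(t_i)}{z-t_i}\longrightarrow\frac1\pi\int\frac{z\cdot\nabla\chi(u)}u\,du=-\bar z .
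\]
We have $\frac1{z-t}=-\frac1t-\frac z{t^2}+\frac{z^2}{t^2(z-t)}$ and $\sum_{t_i\ne0}|t_i|^{-3}<\infty$. So $f_n(z)+a_n+b_nz$ converges at every $z$ outside $\ct$. This proves the equivalences. The same expansion shows that \eqref{:canon} converges locally uniformly apart from finitely many terms, and that $2\partial_zU_\ct=\lim f_n$. Properties (P1) and (P2) are immediate, and (P3) follows from the translation covariance of $f_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:strict}]
\emph{Existence.} We use the following results on the gas confined to a disk with a neutralizing background, rescaled to density $1/\pi$. Bulk local limit points exist and have a.s.\ density $1/\pi$, by the local laws of \cite{AS}. Lebl\'e \cite[Section 1.1]{L} proves that each of them is translation invariant and solves the canonical DLR equations. In those equations the interaction of a rearrangement of the inner points with the exterior is an a.s.\ convergent limit along a fixed smooth dyadic partition of unity.

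Choose that partition so that its partial sums are $\chi_{r_n}$, with $r_n$ a constant multiple of $2^n$. The convergence just mentioned then says that the differences of $\operatorname{Re}(a_nz+b_nz^2/2)$ converge on a disk. So $a_n$ and $b_n$ converge, and the equations of \cite{L} are those of Definition~\ref{d:coulomb} for the potential \eqref{:canon}.

\emph{Strict Coulomb point processes are $\beta$-Coulomb processes.} Average the sums in \eqref{:ld} over $r$ with the probability density $-\frac d{dr}\chi_R(r)$, and pass to a subsequence in $R$. We obtain $r_n\to\infty$ such that $\beta\overline{f_n(x)}\to\mathsf d(x,\ct)$ for $\mu^1$-a.e.\ $(x,\ct)$.

For a disk $\Lambda$, disintegrate $\mu^1$ on $\Lambda\times Q$ with respect to $\ct$, with conditional laws $\lambda_\ct$. By \eqref{:ibp}, for a.e.\ $\ct$ we have $\nabla\lambda_\ct=\mathsf d(\cdot,\ct)\lambda_\ct$ in the sense of distributions on $\Lambda$. The right side is a finite measure, so $\lambda_\ct$ is absolutely continuous. In particular $f_n$ converges at two points. By Lemma~\ref{l:canon}, $\ct\in Q_*$ and $\mathsf d(\cdot,\ct)=\beta\nabla U_\ct$, $\lambda_\ct$-a.e. Then $e^{-\beta U_\ct}\lambda_\ct$ has zero gradient on $\Lambda$ minus the points of $\ct$, a connected open set. Thus $\lambda_\ct$ is proportional to $e^{\beta U_\ct}dx$.

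Now condition $\mu$ on $\cu=\cs|_{\Lambda^c}$ and $\cs(\Lambda)=n$. We have shown that each labeled point, given the others, has the conditional law prescribed by $p_\cu$. Resampling the points in turn shows that their joint law is absolutely continuous. Its density divided by $p_\cu$ is a.e.\ independent of each coordinate, and so is constant.

\emph{$\beta$-Coulomb processes are strict.} Testing (P1) against $\chi_R$ and using \eqref{:growth} gives $\jb{\cs,\chi_R}=\frac1\pi\int\chi_R+O(\log R)$. So the density is a.s.\ $1/\pi$.

Let $\psi$ be a smooth, radial, compactly supported probability density. For a point $x$ of $\cs$, Newton's theorem gives
\begin{equation}\label{:force}
\nabla U_{\cs-\delta_x}(x)=\nabla(U_\cs*\psi)(x)+\sum_{s_i\ne x}\frac{x-s_i}{|x-s_i|^2}\int_{|y|>|x-s_i|}\psi(y)\,dy .
\end{equation}
Take $\psi=k$, and use \eqref{:local} and the boundedness of $\rho_2$. This shows that $\nabla U_\ct(x)$ belongs to $L^1(D\times Q,\mu^1)$. Integration by parts in \eqref{:camp} then gives \eqref{:ibp} with $\mathsf d=\beta\nabla U_\ct(x)$.

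To identify $\mathsf d$ with \eqref{:ld}, take $\psi=k_\delta*\sigma_r$, where $0<\delta<1$ and $\sigma_r$ is the uniform law on the circle of radius $r>2$. The sum in \eqref{:force} differs from the sum in \eqref{:ld} only through points with $||x-s_i|-r|\le\delta$. Since $\rho_2$ is bounded, the difference is $O(\delta)$ in $L^1(D\times Q,\mu^1)$, uniformly in $r$.

The field $F^\delta=\nabla(U_\cs*k_\delta)$ and its derivatives are stationary and square integrable. By \eqref{:growth}, $F^\delta*k_R(0)\to0$ a.s., so their spectral measures have no atom at $0$. Since $\widehat\sigma_r(\xi)\to0$ boundedly for $\xi\ne0$, Sobolev's inequality gives $\E\sup_D|F^\delta*\sigma_r|^2\to0$. By the Cauchy--Schwarz inequality, the first term on the right of \eqref{:force} tends to zero in $L^1(D\times Q,\mu^1)$. Let $r\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Concluding remarks and discussions}\label{s:9}

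\noindent\textbf{1.} In the plane, the answer to Question (iii) of \cite{OS} is that strict Coulomb point processes exist for all $\beta$ and that $\beta_0=0$. The temperature enters one level further down. The Palm measures of order $\ell$ form one equivalence class, and the action of the translations on that class changes from conservative to dissipative at $\beta=4/\ell^2$. This is a transition of the conditional structure of the gas. We make no claim about a singularity of the free energy at these values, or about the freezing expected at much lower temperature.

\medskip
\noindent\textbf{Question.} (i) For $\beta\ell^2>4$, what is the tail of the error $|c(\ct)-\zeta|$ of the best estimator?\\
(ii) Does the criterion $\beta q^2>4$ hold for inserted particles, and for a pinned charge of non-integer strength $q$?

\medskip
\noindent\textbf{2.} The question of \cite{OS} was posed in every dimension, and we have treated only $d=2$. For $d\ge3$, Thoma \cite{T2} has shown that limits of the Coulomb gas are not number rigid, so the analogue of Theorem~\ref{t:1} is not expected there. The energy--entropy balance behind Theorem~\ref{t:3} depends on the interaction being logarithmic, which suggests a different generalization.

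\medskip
\noindent\textbf{Question.} (iii) For the logarithmic gas in $\mathbb{R}^d$, can $\ell$ missing particles be located exactly when $\beta\ell^2>2d$?

\end{document}
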